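\documentclass{amsart}
\usepackage{amsmath,amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{REGULARITY OF LIMITS OF $L^2$-ALMOST EINSTEIN MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

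\begin{abstract}
We consider closed $n$-manifolds with $\int|\Ric-\lambda g|^2\to0$ which
satisfy uniform volume bounds and a uniform Poincar\'e inequality. We show
that a subsequence converges spectrally to a space which is a smooth
Einstein manifold outside a closed set of codimension at least two. No
pointwise curvature bound is assumed, and the exponent $2$ works in every
dimension. The main step is an $\epsilon$-regularity theorem which controls
the metric in harmonic coordinates outside a set of small capacity.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{CC}, Cheeger and Colding, building on work of Anderson \cite{An},
proved that a noncollapsed limit of Einstein manifolds,
$$\Ric_{g_i}=\lambda g_i,$$
is a smooth Einstein manifold outside a closed set of codimension at least
two. Cheeger and Naber \cite{CN} later improved the codimension to four.
Variational problems and geometric flows usually produce metrics which
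solve the equation only approximately, and the natural measure of the error
is the energy
\begin{equation}\label{energy}
\int_{M_i}|\Ric_{g_i}-\lambda g_i|^2.
\end{equation}
We study the problem of whether the regularity theory survives when only
(\ref{energy}) tends to zero.

\smallskip

The existing theory needs more. Under an $L^p$ bound on the Ricci tensor,
it was developed by Petersen and Wei \cite{PW1}, \cite{PW2} and by Tian and
Zhang \cite{TZ} for $p>\frac n2$; see also \cite{Ke}. This threshold is the
reason why \cite{TZ} treats the K\"ahler--Ricci flow only up to complex
dimension three. Carron, Mondello and Tewodrose \cite{CMT} study limits
under a Kato bound, which does not follow from an $L^2$ bound in high
dimensions. Tian and Wang \cite{TW} obtain a smooth Einstein regular set
from a pointwise lower Ricci bound together with an integral condition
along a Ricci flow which exists for a definite time. Bamler's theorem
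\cite{Ba} also requires a flow. To our knowledge, no regularity theorem for
limits was known in dimensions $n\ge5$ when (\ref{energy}) is the only
information on the curvature.

\smallskip

We assume that small balls have volume comparable to $r^n$ and satisfy a
Poincar\'e inequality (Definition \ref{defregular}). These conditions
involve no derivatives of the metric. They hold, for instance, for all
metrics which are uniformly equivalent to a fixed one. In our main Theorem
\ref{main} we show that if (\ref{energy}) tends to zero, then the heat
kernels, eigenvalues and volumes subconverge to those of a space
$$X=\mathcal R\cup\mathcal S,$$
where $\mathcal R$ is a smooth manifold with $\Ric=\lambda g$, and
$\mathcal S$ is closed with $\dim_{\cH}\mathcal S\le n-2$. We do not prove
that $\mathcal S$ has codimension four, and we do not know whether the
Poincar\'e inequality can be dropped.

\smallskip

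In this setting there is no lower bound for the harmonic radius, even near
regular points of the limit (section \ref{motivation}). We replace it by
Theorem \ref{epsreg}, which says that in harmonic coordinates the metric is
nearly constant outside a set whose capacity is superlinearly small. The
proof has two parts. First, the entropy of the heat kernel is almost
monotone, with an error controlled by the $L^2$ norm of the Ricci tensor.
Hence all but very few small balls are almost Euclidean. Second, we sum a
high power of the oscillation of the metric over all balls of a given
radius. These sums satisfy a recursive inequality in which the smaller
scales can be absorbed.

\smallskip

Several of the tools are borrowed. The entropy formula is due to Ni
\cite{Ni}, following Perelman \cite{Pe}, and the use of the pointed entropy
for $\epsilon$-regularity comes from Hein and Naber \cite{HN}. We identify
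limit spaces through their Dirichlet forms as in \cite{CMT}. Renormalizing
a harmonic map by a new matrix at each scale is an idea of \cite{CN} and
\cite{CJN}. Lemma \ref{decay} is the classical argument for elliptic
systems with small oscillation \cite{Gia}, with an additional cutoff.

\section{Background on heat kernels and limit spaces}

This section collects the known results that we use.

\subsection{Volume bounds and the Poincar\'e inequality}

\begin{definition}\label{defregular}
A closed connected Riemannian manifold $(M^n,g)$, $n\ge2$, is
\textbf{$\Lambda$-regular} if its diameter is at most $\Lambda$ and every
ball $B=B(x,r)$ with $r\le1$ satisfies
$$\Lambda^{-1}r^n\le\vol B\le\Lambda r^n,\qquad
\int_B|v-v_B|^2\le\Lambda r^2\int_B|\nabla v|^2\quad\text{for all }v\in H^1(B).$$
\end{definition}

Here $v_B=\fint_Bv$ is the mean value. Unless we say otherwise, constants
depend only on $n$ and $\Lambda$. By theorems of Grigor'yan and
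Saloff-Coste (see \cite{SC}), the heat kernel of a $\Lambda$-regular
manifold satisfies
\begin{equation}\label{gauss}
C^{-1}t^{-\frac n2}e^{-Cd(x,y)^2/t}\le p_t(x,y)\le
Ct^{-\frac n2}e^{-d(x,y)^2/(Ct)},\qquad t\le1.
\end{equation}
Moreover there is $\gamma\in(0,1)$ such that every harmonic function $w$ on
$B(x,r)$, $r\le1$, satisfies
\begin{equation}\label{holder}
\Big(\osc_{B(x,s)}w\Big)^2\le C\Big(\frac sr\Big)^{2\gamma}r^2
\fint_{B(x,r)}|\nabla w|^2,\qquad s\le\frac r2.
\end{equation}

\subsection{Spectral convergence}

The following compactness theorem is due to Kuwae and Shioya \cite{KS} and
Kasue \cite{Ka}; see \cite[Section 1]{CMT} for the form used here.

\begin{proposition}\label{compact}
Let $(M_i,g_i)$ be $\Lambda$-regular, $x_i\in M_i$ and $r_i\in(0,1]$. A
subsequence of $(M_i,r_i^{-2}g_i,x_i)$ converges in the pointed measured
Gromov--Hausdorff sense to a space $(Y,d_0,\m)$, and the following hold.
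\begin{enumerate}
\item The Dirichlet forms $\cE_i$ converge in the sense of Mosco to a
strongly local regular Dirichlet form $\cE$. Its intrinsic distance $d$ is
bi-Lipschitz equivalent to $d_0$, and it satisfies local volume bounds and
Poincar\'e inequalities as in Definition \ref{defregular}. The constants
depend only on $n$ and $\Lambda$.
\item The heat kernels converge locally uniformly to that of $\cE$.
\item A sequence of functions which is bounded in $H^1$ on a ball
subconverges strongly in $L^2$ on smaller balls.
\end{enumerate}
\end{proposition}

We then say that the manifolds \textbf{converge spectrally} to $(Y,d,\m)$.
If $Y$ is compact, then the eigenvalues converge as well. The notation
$B(y,r)$ in $Y$ refers to $d_0$. All other metric notions in $Y$ refer to
$d$.

\begin{remark}\label{test}
Let $\phi$ be continuous, compactly supported and of finite energy on $Y$.
There are $\phi_i\to\phi$, uniformly and with supports in shrinking
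neighborhoods of that of $\phi$, such that $\cE_i(\phi_i)\to\cE(\phi)$. To
get them, apply the heat flow for a time tending slowly to zero to uniform
approximations of $\phi$, and cut off small values. Suppose $v_i\to v$ in
$L^2$ with bounded energy. Lower semicontinuity of the energy, applied to
$\phi_i+sv_i$ for small $s$ of both signs, gives
$\cE_i(v_i,\phi_i)\to\cE(v,\phi)$. Hence, if also
$\Delta v_i\rightharpoonup F$ weakly in $L^2$, then $\Delta v=F$. The same
holds locally.
\end{remark}

\subsection{RCD spaces}\label{rcd}

Let $(Y,d,\m)$ be as in Proposition \ref{compact}, with heat semigroup
$P_t$. For $v,\phi\in C_c(Y)$, $\phi\ge0$ and $0<s<t$ let
$$\mathsf A(s)=\frac12\int(P_{t-s}v)^2P_s\phi,\qquad
\mathsf B(s)=\frac12\int(\Delta P_{t-s}v)^2P_s\phi.$$
The Bakry--\'Emery condition $\mathrm{BE}(K,n)$ states that
\begin{equation}\label{BE}
\mathsf A''\ge2K\mathsf A'+\frac4n\mathsf B
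\end{equation}
in the sense of distributions, for all such $v,\phi,t$. By the Poincar\'e
inequality, functions on $Y$ with bounded gradient are continuous. In this
situation (\ref{BE}) implies that $(Y,d,\m)$ is an $\RCD(K,n)$ space whose
Dirichlet form is $\cE$, see \cite{AGS}, \cite{EKS}, \cite{CM}. The volume
bounds give $\m\ll\cH^n$, and then $\m=c\,\cH^n$ for a constant $c>0$ by
\cite{BGHZ}.

We need the following properties of such spaces. Let $\Theta(y)\in(0,1]$ be
the density of $\cH^n$ at $y$. If $K=0$, let $\Theta(\infty)\le1$ be the
asymptotic volume ratio of $\cH^n$.
\begin{enumerate}
\item[(R1)] Tangent cones are metric cones. So are the tangent cones at
infinity if $K=0$ and $\Theta(\infty)>0$. The measure $\cH^n$ is continuous
under noncollapsed convergence. If $K=0$ and $\Theta(\infty)=1$, then $Y$
is isometric to $\R^n$ \cite{DG}.
\item[(R2)] We have $\Theta(y)=1$ if and only if the tangent cones at $y$
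are Euclidean. This holds almost everywhere, and such a point has a
neighborhood which is a topological $n$-manifold \cite{DG}, \cite{KM}.
\item[(R3)] Either $\dim_{\cH}\{\Theta<1\}\le n-2$, or some open subset of
$Y$ is homeomorphic to a closed half-space in $\R^n$ \cite{DG}, \cite{BNS}.
\item[(R4)] Under convergence of $\RCD(K,n)$ spaces the heat kernels
converge locally uniformly \cite{AHT}. Locally bounded harmonic functions
subconverge to harmonic functions, locally uniformly and strongly in
$H^1_{loc}$ \cite{AH}.
\end{enumerate}

\subsection{The Nash entropy}

Write $p_t(x,\cdot)=(4\pi t)^{-\frac n2}e^{-f}$. The \textbf{Nash entropy
based at $x$} is
$$\cN(x,t)=\int f\,p_t(x,\cdot)-\frac n2.$$
On a closed manifold, $\mathcal W=\frac{d}{dt}(t\cN)$ tends to $0$ as
$t\to0$, and Ni's formula \cite{Ni} reads
\begin{equation}\label{ni}
\frac{d\mathcal W}{dt}=-2t\int\Big(\Big|\nabla^2f-\frac g{2t}\Big|^2
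+\Ric(\nabla f,\nabla f)\Big)p_t(x,\cdot).
\end{equation}
By (\ref{gauss}), the entropies converge locally uniformly in $(x,t)$ under
spectral convergence.

On a metric cone of density $\Theta$ with the measure $c\,\cH^n$, the heat
kernel based at the vertex has $f=\frac{r^2}{4t}+\log(c\,\Theta)$. So for
the spaces of section \ref{rcd}, (R1) and (R4) give
\begin{equation}\label{limits}
\lim_{t\to0}\cN(y,t)=\log\big(c\,\Theta(y)\big),\qquad
\lim_{t\to\infty}\cN(y,t)=\log\big(c\,\Theta(\infty)\big).
\end{equation}
The second formula assumes $K=0$ and $\Theta(\infty)>0$.

\section{Entropy and limit spaces under an $L^2$ bound}

\subsection{Motivation}\label{motivation}

Two examples show what kind of convergence can be expected. Both are
$\Lambda$-regular uniformly in the parameter $\rho$.

\begin{example}
Let $n\ge5$. Take the connected sum of a flat torus with a fixed closed
manifold, scaled down to size $\rho$. Then
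$\int|\Ric|^2=O(\rho^{n-4})\to0$. So the topology is not controlled near
regular points of the limit.
\end{example}

\begin{example}
Let $n\ge6$. Multiply the metric of a flat torus by a function which equals
$\frac14$ on the $\rho$-neighborhood of a closed geodesic and $1$ outside
its $2\rho$-neighborhood. Then $\int|\Ric|^2=O(\rho^{n-5})\to0$. The
spectral limit is the flat torus, but the Gromov--Hausdorff limit keeps the
shortcut. So we have to use $d$ rather than $d_0$. Compare \cite{LNN} for a
similar effect under scalar curvature bounds.
\end{example}

Thus we can only hope to control the metrics outside small sets. The
Einstein equation is quadratic in the first derivatives of the metric. To
pass it to the limit, we need these sets to be small in capacity and not
just in measure.

\subsection{Two estimates}

For a $\Lambda$-regular manifold let
$$D(x,r)=\sup_{s>r}\Big(\fint_{B(x,s)}|\Ric|^2\Big)^{\frac12},\qquad
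\kappa(x,r)=r^2D(x,r).$$
The quantity $\kappa$ is scale invariant. If $d(y,z)\le s$, then
$D(z,s)\le CD(y,s)$. By the weak type $(1,1)$ estimate for the maximal
function, every ball $B(y,r)$ with $r\le1$ contains a point $z$ with
\begin{equation}\label{maximal}
D(z,0)\le CD(y,r).
\end{equation}

\begin{lemma}[Almost monotonicity]\label{mono}
Let $r\le1$ and $I=\int_0^r\big(\kappa(z,s)+\kappa(z,s)^2\big)\frac{ds}s$.
Then
$$\cN(z,r^2)-CI\le\cN(z,t)\le CI\qquad\text{for }0<t\le r^2.$$
\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be the $L^2$ norm for the measure $p=p_t(z,\cdot)$, and let
$\sigma=\|\nabla^2f-\frac g{2t}\|$. Since $\nabla p=-p\nabla f$,
$$\int|\nabla f|^4p=\int\Div(|\nabla f|^2\nabla f)\,p
\le(\sqrt n+2)\,\big\||\nabla f|^2\big\|\,\|\nabla^2f\|.$$
Hence $\||\nabla f|^2\|\le C(\sigma+\frac1t)$. By (\ref{gauss}) we have
$t\|\Ric\|\le C\kappa$, where $\kappa=\kappa(z,\sqrt t)$. Now (\ref{ni})
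gives
$$\frac{d\mathcal W}{dt}\le-2t\sigma^2+C\kappa\Big(\sigma+\frac1t\Big)
\le C\,\frac{\kappa+\kappa^2}t.$$
So on $(0,r^2]$ the function $\mathcal W$ is the sum of a nonincreasing,
nonpositive function and a function with values in $[0,CI]$. The lemma
follows because $\cN(z,t)$ is the mean of $\mathcal W$ over $(0,t)$.
\end{proof}

\begin{lemma}\label{L4}
Let $v$ be smooth on a ball $B=B(y,1)$ of volume at most $\Lambda$, with
$|v|\le1$ and $\int_B(\Delta v)^2\le1$. Then
$$\int_{B(y,\frac12)}\big(|\nabla v|^4+|\nabla^2v|^2\big)
\le C\Big(1+\int_B|\Ric|^2\Big).$$
\end{lemma}

\begin{proof}
Let $\zeta$ be a Lipschitz cutoff function for $B(y,\frac12)$ in $B$. Put
$G=\int\zeta^4|\nabla v|^4$ and $H=\int\zeta^4|\nabla^2v|^2$. Then
$$G=-\int v\Div(\zeta^4|\nabla v|^2\nabla v)\le C\sqrt{GH}+CG^{\frac34},$$
so $G\le C(1+H)$. Next we multiply the identity
$$\Div\big(\nabla_{\nabla v}\nabla v-\Delta v\,\nabla v\big)
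=|\nabla^2v|^2-(\Delta v)^2+\Ric(\nabla v,\nabla v)$$
by $\zeta^4$ and integrate. This gives
$H\le1+\|\Ric\|_{L^2(B)}\sqrt G+C\sqrt H\,G^{\frac14}$. The two
inequalities imply the claim.
\end{proof}

\subsection{The limit spaces}

We apply Proposition \ref{compact} in two situations:
\begin{enumerate}
\item[(a)] $r_i=1$ and $\int_{M_i}|\Ric-\lambda g_i|^2\to0$. We put
$K=\lambda$.
\item[(b)] $r_i\to0$ and $\kappa(x_i,r_i)\to0$. We put $K=0$.
\end{enumerate}
In this section all quantities on $M_i$ refer to the rescaled metrics. For
a map $u=(u^1,\dots,u^n)$ into $\R^n$ we write
$$a^{\alpha\beta}=\langle\nabla u^\alpha,\nabla u^\beta\rangle,$$
and we denote the corresponding matrix for $u_i$ by $a_i$.

\begin{proposition}\label{limit}
In both cases the following hold.
\begin{enumerate}
\item $(Y,d,\m)$ is an $\RCD(K,n)$ space, and $\m=c\,\cH^n$ with $0<c\le1$.
\item For $y\in Y$ and $0<s\le t\le1$ with $|K|t\le1$,
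$$\cN(y,t)-C|K|t\le\cN(y,s)\le C|K|t.$$
\item Let $u_i:B(y_i,r)\to\R^n$ be harmonic with bounded energy, where
$y_i\to y$ and $u_i(y_i)=0$. Then $\nabla^2u_i$ is bounded in $L^2_{loc}$.
A subsequence converges locally uniformly to a harmonic map $u$, and
$a_i\to a$ strongly in $L^1_{loc}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Approximate the functions $v$ and $\phi$ in (\ref{BE}) uniformly by $v_i$
and $\phi_i\ge0$ with uniformly bounded supports. By the Bochner formula,
(\ref{BE}) holds on $M_i$ up to the error
$$2\int|\Ric-Kg|\,|\nabla P_{t-s}v_i|^2P_s\phi_i.$$
For $s$ in a compact subset of $(0,t)$, the functions $P_{t-s}v_i$ are
bounded and their Laplacians are bounded in $L^2$. Cover $M_i$ by balls
$B(y,\frac12)$ with bounded overlap. By Lemma \ref{L4} and (\ref{gauss}),
the error is at most
$$C'\sum_ye^{-d(y,x_i)^2/C'}\,\|\Ric-Kg\|_{L^2(B(y,1))}
\big(1+\|\Ric\|_{L^2(B(y,1))}\big),$$
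where $C'$ is independent of $i$. In case (a) this clearly tends to zero.
In case (b) it does so because
$\|\Ric\|_{L^2(B(y,1))}\le C\kappa(x_i,1)(1+d(y,x_i))^{n/2}$. Spectral
convergence gives $\mathsf A_i\to\mathsf A$ and
$\liminf\mathsf B_i\ge\mathsf B$. So (\ref{BE}) holds on $Y$, and section
\ref{rcd} gives (1), except for the bound $c\le1$.

Let $y_i\to y$ and $0<\rho\le1$. In both cases
$\limsup D(y_i,\rho)\le\sqrt n|K|$. Choose $z_i\in B(y_i,\rho)$ as in
(\ref{maximal}) and apply Lemma \ref{mono} at $z_i$. Letting $i\to\infty$
and then $\rho\to0$, we get (2). At a point with $\Theta=1$, (2) and
(\ref{limits}) give $c\le1$.

In (3), locally uniform convergence follows from (\ref{holder}). By Lemma
\ref{L4}, $\nabla^2u_i$ and $a_i$ are bounded in $L^2_{loc}$. For each
$\xi\in\R^n$ the functions $|\nabla(\xi\cdot u_i)|$ are therefore bounded
in $H^1_{loc}$, and they subconverge strongly in $L^2_{loc}$. By
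polarization $a_i$ subconverges strongly in $L^1_{loc}$. Finally we apply
Remark \ref{test} to the equations $\Delta u_i^\alpha=0$ and
$\Delta(u_i^\alpha u_i^\beta)=2a_i^{\alpha\beta}$. It shows that $u$ is
harmonic and that the limit of $a_i$ is $a$.
\end{proof}

\begin{lemma}\label{euclid}
Suppose that in case (b) the space $(Y,d)$ is isometric to $\R^n$. Then
there are harmonic maps $u_i:B(x_i,2)\to\R^n$ with $a_i\to I$ in
$L^1_{loc}$. Moreover $c=1$.
\end{lemma}

\begin{proof}
We take the limit of the $x_i$ as the origin. Let $v$ be smooth with
compact support and equal to a coordinate function near the closure of
$B(0,2)$. Choose $v_i\to v$ as in Remark \ref{test}, and replace $v_i$ in
$B(x_i,2)$ by the harmonic function with the same boundary values. Any
limit $v'$ of these functions equals $v$ outside the closure of $B(0,2)$
and has $\cE(v')\le\cE(v)$. Since $v$ is harmonic near that set,
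$\cE(v')=\cE(v)+\cE(v'-v)$, and so $v'=v$. This gives harmonic maps $u_i$
converging to the identity, and $a_i\to I$ by Proposition \ref{limit}.

Let $B'$ be a small Euclidean ball about $0$, and let
$\Omega_i=B(x_i,1)\cap u_i^{-1}(B')$. For large $i$ the map
$u_i:\Omega_i\to B'$ is proper. Let $\psi$ be a smooth cutoff function on
matrices, equal to $1$ where $|a-I|\le\frac14$ and to $0$ where
$|a-I|\ge\frac12$. Consider the smooth function
$$\nu_i(\xi)=\sum_{z\in\Omega_i,\ u_i(z)=\xi}\psi(a_i(z)),\qquad\xi\in B'.$$
The area formula gives
$$\int_{B'}\nu_i=\int_{\Omega_i}\psi(a_i)\sqrt{\det a_i}\to c\,|B'|,\qquad
\int_{B'}|\nabla\nu_i|\le C\int_{\Omega_i\cap\{\psi(a_i)\ne1\}}
|\nabla^2u_i|\to0.$$
Hence $\nu_i\to c$ in $L^1(B')$. But $\nu_i$ is an integer outside the
image of $\{0<\psi(a_i)<1\}$, whose measure tends to zero. So $c$ is an
integer, and $c=1$.
\end{proof}

\begin{corollary}\label{volume}
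In case (a) we have $c=1$.
\end{corollary}

\begin{proof}
Let $x\in Y$ have $\Theta(x)=1$. By (R4), $\cN(y,t)\to\log c$ if $t\to0$
and $d(x,y)/\sqrt t$ stays bounded. A diagonal argument therefore gives a
limit $Y'$ of type (b) on which $\cN\equiv\log c$. The first formula in
(\ref{limits}), at a point of density one, shows that the measure of $Y'$
is $c\,\cH^n$. The second then gives $\Theta(\infty)=1$. So $Y'$ is
Euclidean, and Lemma \ref{euclid} applies.
\end{proof}

\section{Harmonic coordinates and $\epsilon$-regularity}

\subsection{The oscillation of the metric}

Let $u$ be a harmonic map from an open subset of a $\Lambda$-regular
manifold to $\R^n$. Where $a$ is invertible, $u$ is a local coordinate
system and $a$ is the inverse of the metric. In these coordinates the
components of $-\nabla^2u^\alpha$ are the Christoffel symbols. So the
Bochner formula takes the form
\begin{equation}\label{system}
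\Delta a^{\alpha\beta}=2\Ric(\nabla u^\alpha,\nabla u^\beta)
+Q^{\alpha\beta}(a,\partial a),
\end{equation}
where $Q$ is quadratic in $\partial a$ and smooth in $a$.

Let $\dist(A,A')=|\log(A^{-\frac12}A'A^{-\frac12})|$ be the invariant
distance between positive definite matrices. We set it equal to $\infty$ if
one of the matrices is degenerate. By (\ref{system}),
\begin{equation}\label{ineq}
|\Delta a|\le C(n)\big(|\nabla a|^2+|\Ric|\big)\qquad
\text{where }\dist(a,I)\le1.
\end{equation}

\begin{definition}
Taking infima over positive definite matrices $A$, we put
\begin{align*}
E(y,r)&=\inf_A\fint_{B(y,r)}|A^{-\frac12}aA^{-\frac12}-I|,\\
e(y,r)&=\inf_A\fint_{B(y,r)}\min\{\dist(a,A),1\}^2.
\end{align*}
If $e(y,r)<1$, the second infimum is attained, and $A(y,r)$ denotes a
minimizer.
\end{definition}

Both quantities are invariant under scaling and under linear changes of
$u$. We have $e\le1$ and $e\le CE$. If $B(z,s)\subset B(y,r)$, then
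$e(z,s)\le\Lambda^2(r/s)^ne(y,r)$, and likewise for $E$. Suppose that the
intersection of two balls fills a fraction $\mu$ of each. Then the triangle
inequality gives
\begin{equation}\label{chain}
\min\big\{\dist\big(A(y,r),A(z,s)\big),1\big\}
\le\mu^{-\frac12}\big(\sqrt{e(y,r)}+\sqrt{e(z,s)}\big).
\end{equation}

The first lemma says that small oscillation persists where the entropy is
almost zero. It is a version of the transformation theorem of \cite{CJN}.

\begin{lemma}\label{flat}
There are $\theta_0,\tau_0>0$ such that for $0<\theta\le\theta_0$ and
$0<\tau\le\tau_0$ there is $\delta_1=\delta_1(\theta,\tau)>0$ with the
following property. Suppose that $r\le\delta_1$, that
$\kappa(y,r)\le\delta_1$, and that some $z\in B(y,r)$ satisfies
$\cN(z,t)\ge-\delta_1$ for $r^2\le t\le r^2/\delta_1$. Then
\begin{enumerate}
\item there is a harmonic map $u:B(y,2r)\to\R^n$ with $E(y,r)\le\tau$;
\item every harmonic map $u:B(y,r)\to\R^n$ with $E(y,r)\le\tau$ satisfies
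$E(y,\theta r)\le\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take counterexamples with $\delta_1\to0$ and rescale them to $r=1$. They
subconverge to a limit of type (b) with a point $z$ such that
$\cN(z,t)\ge0$ for all $t\ge1$. By (\ref{limits}) we get
$c\,\Theta(\infty)\ge1$. Since $c\le1$, the limit is $\R^n$. So (1) holds
for large $i$ by Lemma \ref{euclid}.

For (2), normalize $u_i$ so that $u_i(y_i)=0$ and
$\fint_{B(y_i,1)}|a_i-I|\le2\tau$. Proposition \ref{limit} gives a limit
$u$ which is harmonic on a Euclidean ball of definite radius about $y$,
with $\int|a-I|\le C\tau$. We now shrink this ball a fixed number of times.
From $\Delta\tr a=2|\nabla^2u|^2$ we get $\int|\nabla^2u|^2\le C\tau$. Then
$|\nabla^2u|^2\le C\tau$, since $\nabla^2u$ is harmonic. Thus
$|\Delta a|\le C\tau$, and interior estimates give
$|a-I|+|\nabla a|\le C\tau$. If $\tau_0$ is small we may use $A=a(y)$, and
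we obtain
$$\limsup_{i\to\infty}E(y_i,\theta)\le C\theta\tau.$$
This is a contradiction if $C\theta_0<1$.
\end{proof}

Lemma \ref{flat} gives no decay. For decay we have to control the set on
which $a$ is far from its typical value. Given $\delta_0>0$, let
$$h(y,r)=\inf_\chi\fint_{B(y,r)}\big(r^2|\nabla\chi|^2+(1-\chi)^2\big).$$
The infimum is over Lipschitz functions $\chi:B(y,r)\to[0,1]$ which vanish
wherever $\dist(a,A(y,r))\ge\delta_0$. Thus $h$ is the normalized capacity
of that set.

\begin{lemma}\label{decay}
For all sufficiently small $\theta$ there is $C_\theta$ such that the
following holds for all sufficiently small $\delta_0$. If $u$ is harmonic
near the closure of $B(y,r)$, $r\le1$ and $e(y,r)<1$, then
$$e(y,\theta r)\le\theta^\gamma e(y,r)
+C_\theta\Big(h(y,r)+r^2\fint_{B(y,r)}|\Ric|\Big).$$
\end{lemma}

\begin{proof}
We may assume that $r=1$ and $A(y,1)=I$. Write $B_s=B(y,s)$, $e=e(y,1)$ and
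$b=a-I$. Fix an admissible $\chi$, and let
$$X=\fint_{B_1}\big(|\nabla\chi|^2+(1-\chi)^2+|\Ric|\big).$$
On $\{\chi>0\}$ we have $|b|\le2\delta_0$ and (\ref{ineq}). Also
$\int_{\{\chi>0\}}|b|^2\le Ce$. We integrate $\Delta b$ against
$\zeta^2\chi^2b$, where $\zeta$ is a cutoff function for $B_{1/2}$. For
small $\delta_0$ the quadratic term is absorbed, and we get
$$\int_{B_{1/2}}\chi^2|\nabla b|^2\le C(e+X).$$
So $v=\chi^2b$ satisfies $\int_{B_{1/2}}|\nabla v|^2\le C(e+X)$.

Let $w$ be harmonic in $B_{1/2}$ with $\phi=v-w\in H^1_0(B_{1/2})$. By the
maximum principle $|\phi|\le C\delta_0$. On $B_{1/2}$ we have
\begin{align*}
\int|\nabla\phi|^2=\int\langle\nabla v,\nabla\phi\rangle
&=\int\Big(-\chi^2\phi\,\Delta b
-2\chi\phi\,\langle\nabla b,\nabla\chi\rangle
+2\chi b\,\langle\nabla\chi,\nabla\phi\rangle\Big)\\
&\le C\delta_0\int\chi^2|\nabla b|^2+CX+\frac12\int|\nabla\phi|^2.
\end{align*}
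Hence $\int|\nabla\phi|^2\le C(\delta_0e+X)$. Let $\bar v$ be the mean of
$v$ on $B_\theta$. We apply (\ref{holder}) to $w$ and the Poincar\'e
inequality to $\phi$, and obtain
$$\fint_{B_\theta}|v-\bar v|^2
\le C(\theta^{2\gamma}+\delta_0\theta^{-n})e+C\theta^{-n}X.$$
Finally, $\min\{\dist(a,I+\bar v),1\}\le C(|v-\bar v|+1-\chi)$ at every
point. The lemma follows by choosing first $\theta$ and then $\delta_0$
small.
\end{proof}

From now on we fix $q=6/\gamma$. We also fix $\theta<\frac14$, so small
that Lemmas \ref{flat} and \ref{decay} apply and
\begin{equation}\label{theta}
2^q\theta^3\le\tfrac14,\qquad\theta^{\gamma/2}\le\tfrac12.
\end{equation}
Then we fix $\delta_0$ as in Lemma \ref{decay}. We take it smaller than a
dimensional constant, which will be needed in section \ref{limitsection}.

\subsection{The $\epsilon$-regularity theorem}

\begin{theorem}\label{epsreg}
There are $\delta>0$ and $C<\infty$, depending only on $n$ and $\Lambda$,
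with the following property. Let $M$ be $\Lambda$-regular, let
$r\le\delta$, and let $u$ be harmonic near the closure of $B(x,2r)$.
Suppose that $E(x,2r)\le\delta$, that $\kappa(x,r)\le\delta$, and that
$$\cN(z,t)\ge-\delta\qquad\text{for }z\in B(x,2r),\quad r^2\le t\le r^2/\delta.$$
Then
$$h(x,\theta r)\le C\big(e(x,2r)^q+\kappa(x,r)^2\big).$$
\end{theorem}

\begin{proof}
Rescale so that $r=1$. Put $B=B(x,1)$, $r_k=\theta^k$, $e_*=e(x,2)$ and
$\kappa_*=\kappa(x,1)$. We will choose a large integer $J$ and small
numbers $\tau,\eta,\delta$, in this order. Constants denoted by $C_0$ are
independent of all four. Constants denoted by $C$ may depend on $J$, $\tau$
and $\eta$, but not on $\delta$. The proof has five steps.

\smallskip

\noindent 1. \emph{Bad sets and weights.} Let $S_0=M\setminus B$ and
$$S_j=\{z\in B:\ \kappa(z,r_j)>\eta\,r_j^{1/4}\},\qquad j\ge1.$$
For $z\in B$ we have $\kappa(z,1)\le C_0\kappa_*\le\eta$ if $\delta$ is
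small. So each $z\in S_j$, $j\ge1$, is the center of a ball of radius
between $r_j$ and $1$ on which the mean of $|\Ric|^2$ exceeds
$\eta^2r_j^{-7/2}$. The Vitali covering lemma gives
\begin{equation}\label{bad}
\vol\{d(\cdot,S_j)\le4r_j\}\le C\kappa_*^2\,r_j^{7/2},\qquad j\ge1.
\end{equation}
In particular $S_1$ is empty if $\delta$ is small. Define
$$\omega_k(z)=\min\Big\{1,\ \min_{0\le j\le k}\frac{d(z,S_j)}{r_j}\Big\},
\qquad w_k=\omega_k^{\,nq+3},$$
and
$$\mathcal M_k=r_k^{-2}\int_Bw_k(z)\,e(z,r_k)^q\,dz.$$
Our aim is the estimate
\begin{equation}\label{aim}
\mathcal M_k\le C(e_*^q+\kappa_*^2)\,r_k\qquad\text{for all }k\ge0.
\end{equation}

\smallskip

\noindent 2. \emph{Balls of positive weight are almost flat.} We claim that
\begin{equation}\label{small}
e(z,r_j)\le C_0\tau\qquad\text{if }\omega_k(z)>0\text{ and }0\le j\le k.
\end{equation}
Such a point $z$ lies in $B$, and $\kappa(z,r_j)\le\eta r_j^{1/4}$ for all
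$j\le k$. Fix $j\le k$ and choose $z'\in B(z,r_j)$ as in (\ref{maximal}).
Then $\kappa(z',s)\le C_0\eta s^{1/4}$ for all $s\le1$. By Lemma \ref{mono}
and our hypothesis,
$$\cN(z',t)\ge-\delta-C_0\eta\qquad\text{for }0<t\le1/\delta.$$
So Lemma \ref{flat} applies to $B(z,r_j)$ if $\eta$ and $\delta$ are small
in terms of $\tau$. Since $E(z,1)\le C_0\delta\le\tau$, induction gives
$E(z,r_j)\le\tau$ for $j\le k$. This proves (\ref{small}).

We also need to know that
\begin{equation}\label{finite}
\mathcal M:=\sup_k\mathcal M_k/r_k<\infty.
\end{equation}
Let $\omega_k(z)>0$. By (\ref{chain}) and (\ref{small}),
$\dist(A(z,r_k),A(x,2))\le C_0\sqrt\tau\,(k+1)$. If $\tau$ is small,
$B(z,r_k)$ therefore contains a point at which $a\ge c'r_k^{1/4}I$. Here
$c'>0$ depends on $u$, but not on $z$ or $k$. Since $a$ is Lipschitz on the
closure of $B(x,2)$, it follows that $e(z,r_k)\le C'r_k^{3/2}$, with $C'$
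depending on $M$ and $u$. As $q\ge6$, we get (\ref{finite}).

\smallskip

\noindent 3. \emph{A capacity estimate in terms of smaller scales.} Let
$$L_k=\{y:\ d(y,S_j)\le4r_k\text{ for some }0\le j\le k\},$$
and fix $y\notin L_k$. For $l>k$ let $Z_l$ be the set of points $z$ in the
closure of $B(y,r_k)$ which satisfy one of the following conditions:
\begin{enumerate}
\item[(i)] $d(z,S_l)\le2r_l$;
\item[(ii)] $l\ge k+J$, $\ d(z,S_j)>2r_j$ for $k<j\le l$, and
$e(z,r_{l+1})>(l-k)^{-4}$.
\end{enumerate}
Suppose that a point $z$ of this closed ball lies in no $Z_l$. Then
$\omega_l(z)>0$ for all $l$, so (\ref{small}) holds at all scales. Moreover
$e(z,r_{l+1})\le(l-k)^{-4}$ for $l\ge k+J$. By (\ref{chain}), the matrices
$$A(y,r_k),\ A(z,r_{k+1}),\ A(z,r_{k+2}),\ \dots$$
form a chain of total length at most $C_0(J\sqrt\tau+J^{-1})$. Their limit
is $a(z)$, because $a$ is continuous and $e(z,r_l)\to0$. We require $J$ to
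be so large, and then $\tau$ so small, that this length is less than
$\delta_0$.

Thus the $Z_l$ cover the compact subset of the closed ball on which
$\dist(a,A(y,r_k))\ge\delta_0$. Finitely many of the open sets
$\{d(\cdot,Z_l)<r_l/4\}$ already cover it. Let $1-\chi$ be the maximum of
the corresponding functions $\min\{1,(2-4d(\cdot,Z_l)/r_l)_+\}$. With
$T_l=\{d(\cdot,Z_l)<r_l/2\}$, this choice of $\chi$ shows that
$$h(y,r_k)\le C_0\,r_k^{2-n}\sum_{l>k}r_l^{-2}\vol T_l.$$

Let $z$ satisfy (ii), and let $d(z,z')<r_l/2$. Then
$B(z,r_{l+1})\subset B(z',r_l)$, and so
$e(z',r_l)\ge C_0^{-1}(l-k)^{-4}$. For $j\le k$ we have
$d(z',S_j)\ge\frac12d(y,S_j)$, since $y\notin L_k$. For $k<j\le l$ we have
$d(z',S_j)\ge r_j$. Hence $\omega_l(z')\ge\frac12\omega_k(y)$. We conclude
that
\begin{equation}\label{cap}
w_k(y)\,h(y,r_k)\le C_0\,r_k^{2-n}\int_{B(y,2r_k)}\Phi_k,
\end{equation}
where
$$\Phi_k=\sum_{l>k}r_l^{-2}\,\mathbf 1_{\{d(\cdot,S_l)\le3r_l\}}
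+\sum_{l\ge k+J}(l-k)^{4q}\,r_l^{-2}\,w_l\,e(\cdot,r_l)^q.$$
By (\ref{bad}) and the definition of $\mathcal M$,
\begin{equation}\label{Phi}
\int\Phi_k\le C\kappa_*^2\,r_k+\epsilon_J\,\mathcal M\,r_k,\qquad
\epsilon_J:=\sum_{j\ge J}j^{4q}\theta^j.
\end{equation}

\smallskip

\noindent 4. \emph{The recursive inequality.} Since $w_{k+1}\le w_k$,
$$\mathcal M_{k+1}\le\theta^{-2}r_k^{-2}\int_Bw_k(y)\,e(y,r_{k+1})^q\,dy.$$
We first estimate the contribution of $L_k$. Where $d(y,S_0)\le4r_k$, we
have $w_k\le C_0r_k^{nq+3}$ and $e(y,r_{k+1})\le C_0r_k^{-n}e_*$. This set
contributes at most $C_0e_*^qr_k$. Where $d(y,S_j)\le4r_k$ with
$1\le j\le k$, we have $w_k\le C_0(r_k/r_j)^4$ and $e\le1$. By (\ref{bad})
these sets contribute at most
$$C\kappa_*^2\,r_k^{-2}\sum_{j=1}^k\Big(\frac{r_k}{r_j}\Big)^4r_j^{7/2}
\le C\kappa_*^2\,r_k.$$

For $y\notin L_k$ we use Lemma \ref{decay}. Since $e\le1$, $q\ge2$ and
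$\gamma q=6$, it gives
$$e(y,r_{k+1})^q\le2^q\theta^6e(y,r_k)^q
+C_0\Big(h(y,r_k)+r_k^4\fint_{B(y,r_k)}|\Ric|^2\Big).$$
We multiply by $\theta^{-2}r_k^{-2}w_k(y)$, insert (\ref{cap}), and
integrate in $y$. By Fubini's theorem, (\ref{Phi}) and (\ref{theta}), we
arrive at
$$\mathcal M_{k+1}\le\frac\theta4\,\mathcal M_k
+C_0\,\epsilon_J\,\mathcal M\,r_k+C(e_*^q+\kappa_*^2)\,r_k.$$
Since $C_0$ does not depend on $J$, we may require that
$C_0\epsilon_J\le\theta/4$. Then
$$\frac{\mathcal M_{k+1}}{r_{k+1}}\le\frac12\mathcal M+C(e_*^q+\kappa_*^2).$$
Also $\mathcal M_0\le C_0e_*^q$. By (\ref{finite}) we can absorb
$\frac12\mathcal M$, and (\ref{aim}) follows.

\smallskip

\noindent 5. \emph{Conclusion.} Since $S_1$ is empty and $4\theta<1$, we
have $x\notin L_1$ and $w_1(x)=1$. The theorem now follows from
(\ref{cap}), (\ref{Phi}) and (\ref{aim}) with $y=x$ and $k=1$.
\end{proof}

\section{Regularity of the limit}\label{limitsection}

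We can now prove the main result.

\begin{theorem}\label{main}
Let $\lambda\in\R$, and let $(M_i^n,g_i)$ be $\Lambda$-regular manifolds
with
$$\int_{M_i}|\Ric_{g_i}-\lambda g_i|^2\to0.$$
Then a subsequence converges spectrally to a compact $\RCD(\lambda,n)$
space $(X,d,\cH^n)$. In particular $\vol M_i\to\cH^n(X)$. There is
$\epsilon=\epsilon(n,\Lambda)>0$ such that the following hold.
\begin{enumerate}
\item The set $\mathcal R=\{\Theta>1-\epsilon\}$ is open and equals
$\{\Theta=1\}$.
\item $\mathcal R$ is locally isometric to a smooth Riemannian manifold
with $\Ric=\lambda g$.
\item $\dim_{\cH}(X\setminus\mathcal R)\le n-2$.
\end{enumerate}
\end{theorem}

\begin{proof}
The convergence follows from Proposition \ref{limit} and Corollary
\ref{volume}. Let $x\in\mathcal R$ and $x_i\to x$. We prove (1)--(3) in
four steps.

\smallskip

\noindent 1. \emph{Decay of the oscillation.} By (\ref{limits}), the
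continuity of $\cN$ and Proposition \ref{limit}(2), there are $t_0>0$ and a
neighborhood of $x$ on which $\cN(\cdot,t)>-4\epsilon$ for all $t\le t_0$.
For fixed $r$ we have $\limsup\kappa(y_i,r)\le\sqrt n|\lambda|r^2$,
uniformly in $y_i$.

Fix a small $\tau>0$, and then take $\epsilon$ and $\rho$ small. For each
fixed $r\le\rho$ and all large $i$, the hypotheses on $r$, $\kappa$ and
$\cN$ in Lemma \ref{flat} and Theorem \ref{epsreg} then hold at all points
of $B(x_i,\rho)$. Lemma \ref{flat}(1) gives harmonic maps $u_i$ with
$E(x_i,\rho)\le2^{-n}\Lambda^{-2}\tau$. We normalize them by affine maps
and pass to a limit $u$ as in Proposition \ref{limit}(3).

Let $y\in B(x,\rho/2)$, $y_i\to y$ and $\rho_k=\theta^k\rho/2$. By Lemma
\ref{flat}(2), $E(y_i,\rho_k)\le\tau$ for each $k$ and all large $i$. So
the numbers $e_k=\limsup_ie(y_i,\rho_k)$ are at most $C\tau$, and Theorem
\ref{epsreg} applies with $r=\rho_k$ for $k\ge1$. Together with Lemma
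\ref{decay} it gives
$$e_{k+2}\le\theta^\gamma e_{k+1}+Ce_{k-1}^q+C'\theta^{2k}.$$
Here and below $C'$ may depend on the sequence and on $x$, but not on $k$,
$i$ or $y$. If $\tau$ is small, then
$Ce_{k-1}^{q-1}\le\frac14\theta^{3\gamma/2}$. By (\ref{theta}) and
induction, $e_k\le C'\rho_k^{\gamma/2}$. Since $q\gamma/2=3$, Theorem
\ref{epsreg} now yields
\begin{equation}\label{final}
\limsup_{i\to\infty}e(y_i,\rho_k)\le C'\rho_k^{\gamma/2},\qquad
\limsup_{i\to\infty}h(y_i,\rho_k)\le C'\rho_k^3\qquad(k\ge2).
\end{equation}
By (\ref{chain}), the matrices $A(y_i,\rho_k)$ subconverge as $i\to\infty$,
and their limits converge as $k\to\infty$ at the rate $\rho_k^{\gamma/4}$.
Since $a_i\to a$ in $L^1_{loc}$, Campanato's argument shows that $a$ has a
H\"older continuous, positive definite representative near $x$. After a
linear change of coordinates we may assume that $\dist(a,I)<\delta_0/2$ on
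a small ball about $x$. We work in this ball from now on.

\smallskip

\noindent 2. \emph{The map $u$ is a chart.} Let $y$ be a point of this
ball. By (R4), every tangent cone at $y$ carries a harmonic map whose
matrix is the constant $a(y)$. By the Bochner inequality and the splitting
theorem \cite{Gig}, the cone is $\R^n$. So $\Theta(y)=1$, which proves (1).

Now let $y_j\ne z_j$ both tend to $y$, and blow up $X$ about $y_j$ at the
scale $d(y_j,z_j)$. In the same way the limit is $\R^n$, and $u$ converges
to an affine map with matrix $a(y)$. Hence
$$\frac{|a(y)^{-\frac12}(u(y_j)-u(z_j))|}{d(y_j,z_j)}\to1.$$
Thus $u$ is locally bi-Lipschitz. By (R2) and invariance of domain, it is a
chart near $x$. Since $X$ is a length space, the last formula also shows
that $d$ is locally the distance of the continuous Riemannian metric
$g=a^{-1}$. So $\cH^n$ and $\cE$ are locally the volume and the Dirichlet
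form of $g$.

\smallskip

\noindent 3. \emph{The Einstein equation.} Let $V$ be a small ball about
$x$ whose closure lies in this chart, and let $V_i$ be the corresponding
balls in $M_i$. Cover $V_i$ by at most $C\rho_k^{-n}$ balls
$B(y_i,\rho_k/2)$. On each doubled ball take a function $\chi_y$ which
nearly attains $h(y_i,\rho_k)$, and a cutoff function $\zeta_y$ equal to
$1$ on the smaller ball. Let $1-\chi=\max_y\zeta_y(1-\chi_y)$. By
(\ref{final}),
$$\limsup_{i\to\infty}\int_{V_i}\big(|\nabla\chi|^2+(1-\chi)^2\big)
\le C'\rho_k.$$
Letting $k\to\infty$ slowly, we obtain Lipschitz functions
$\chi_i:V_i\to[0,1]$ with
\begin{equation}\label{cutoff}
\int_{V_i}\big(|\nabla\chi_i|^2+(1-\chi_i)^2\big)\to0,\qquad
\dist(a_i,I)\le2\delta_0\ \text{ on }\{\chi_i>0\}.
\end{equation}
On $\{\chi_i>0\}$ we have $|\nabla a_i|\le C|\nabla^2u_i|$. So the
functions $v_i=\chi_i^2(a_i-I)$ are bounded in $H^1(V_i)$. They converge to
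$a-I$ in $L^2$, and hence $a\in H^1_{loc}(V)$. For
$\phi\in C_c^\infty(u(V))$, harmonicity of $u_i$ and (\ref{cutoff}) give
\begin{equation}\label{weak}
\begin{aligned}
\int\phi(u_i)\chi_i^2\langle\nabla u_i^\alpha,\nabla a_i\rangle
&=-\int v_i\,a_i^{\alpha\beta}\,\partial_\beta\phi(u_i)+o(1)\\
&\to\int\phi(u)\langle\nabla u^\alpha,\nabla a\rangle.
\end{aligned}
\end{equation}

We improve this to strong convergence. Fix $\zeta\in C_c^\infty(u(V))$, and
write $\zeta_i=\zeta(u_i)$. Given $0<\sigma\le\delta_0$, choose a smooth
matrix valued function $F$ on $\R^n$ such that $F(u)$ is $\sigma$-close to
$a$, both uniformly and in $H^1$, near the support of $\zeta(u)$. Put
$F_i=F(u_i)$, $b_i=a_i-F_i$ and
$$\mathcal D_i=\int\zeta_i^2\chi_i^2|\nabla b_i|^2
=\int\zeta_i^2\chi_i^2\langle\nabla a_i,\nabla b_i\rangle
-\int\zeta_i^2\chi_i^2\langle\nabla F_i,\nabla b_i\rangle.$$
By (\ref{weak}) the last integral tends to
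$\int\zeta(u)^2\langle\nabla F(u),\nabla(a-F(u))\rangle$, which is
$O(\sigma)$. The first integral on the right equals
$$-\int\zeta_i^2\chi_i^2\,b_i\,\Delta a_i
-\int b_i\,\langle\nabla(\zeta_i^2\chi_i^2),\nabla a_i\rangle.$$
On the support of the integrands we have $|b_i|\le C(n)\delta_0$. Moreover
$|b_i|\le2\sigma$ there, outside a set whose volume tends to zero. By
(\ref{ineq}),
$$|\Delta a_i|\le C(n)\big(|\nabla b_i|^2+|\nabla F_i|^2+|\Ric|\big).$$
Using (\ref{cutoff}), we conclude that
$$\mathcal D_i\le C(n)\delta_0\,\mathcal D_i+C'\sigma+o(1),$$
where $C'$ may now also depend on $\zeta$. We have fixed $\delta_0$ so
small that $C(n)\delta_0\le\frac12$. Hence
$\limsup\mathcal D_i\le C'\sigma$.

Now we test (\ref{system}) with $\chi_i^2\phi(u_i)$, where $\zeta=1$ on the
support of $\phi$. The left side converges by (\ref{weak}) and
(\ref{cutoff}). The Ricci term converges to the integral of
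$2\lambda a\,\phi(u)$. In the quadratic term we may replace $\partial a_i$
by $(\partial F)(u_i)$, with an error of at most $C'\sqrt\sigma+o(1)$.
Letting $i\to\infty$ and then $\sigma\to0$, we find that
$$\Delta_ga=2\lambda a+Q(a,\partial a)$$
holds weakly. This is an elliptic system with diagonal principal part and
quadratic growth in the gradient. Its H\"older continuous $H^1$ solutions
are smooth \cite[Chapter VI]{Gia}. So $g$ is smooth. Since the coordinates
are harmonic, comparison with (\ref{system}) gives $\Ric_g=\lambda g$. This
proves (2).

\smallskip

\noindent 4. \emph{The singular set.} We first show that, for large $i$,
the restriction of $u_i$ to a small ball about $x_i$ has odd degree over
points near $u(x)$. The count in the proof of Lemma \ref{euclid} applies to
the present maps, because $|a-I|<\frac14$ and $\cH^n$ is the volume of $g$.
It gives $\nu_i\to1$ in $L^1$.

The functions $|\nabla u_i|^2$ converge in $L^1$ to a bounded function. So
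their local maximal functions are bounded by a fixed constant outside sets
whose volume tends to zero. By the Poincar\'e inequality, $u_i$ is
uniformly Lipschitz outside these sets \cite{HK}. Extending, we get
uniformly Lipschitz maps $\tilde u_i$ with $\sup|\tilde u_i-u_i|\to0$. For
all $\xi$ near $u(x)$ outside a set of measure tending to zero, $\xi$ then
has exactly one preimage under $\tilde u_i$, and the differential is
invertible there. Hence $\tilde u_i$, and so also $u_i$, has odd degree.

If (3) fails, then by (R3) there is a homeomorphism $\Psi$ from an open
subset of $X$ onto a closed half-space. Let $\Psi_i$ be continuous maps
from open subsets of $M_i$ to this half-space which approximate $\Psi$
uniformly on larger and larger compact sets. As $M_i$ has no boundary, the
degree mod $2$ of $\Psi_i$ is constant on any fixed ball about the origin
of $\R^n$, for large $i$. It vanishes, since $\Psi_i$ misses the opposite
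half-space. Choose $x\in\mathcal R$ with $\Psi(x)$ in the open half-space.
Near $x_i$ the maps $u_i$ and $u\circ\Psi^{-1}\circ\Psi_i$ are uniformly
close. So $u_i$ has even degree, which is a contradiction.
\end{proof}

The density gap in Theorem \ref{main} has the following consequence.

\begin{corollary}
There is $\epsilon'=\epsilon'(n,\Lambda)>0$ with the following property.
Let $M_i^n$ be $\Lambda$-regular manifolds with
$$\int_{M_i}|\Ric_{g_i}-(n-1)g_i|^2\to0,\qquad
\vol M_i\ge(1-\epsilon')\vol S^n.$$
Then the $M_i$ converge spectrally to the unit sphere. In particular
$\vol M_i\to\vol S^n$.
\end{corollary}

\begin{proof}
Let $X$ be any subsequential limit. The Bishop--Gromov inequality on $X$
gives $\Theta\ge1-\epsilon'$ everywhere. If $\epsilon'<\epsilon$, then $X$
is a smooth closed Einstein manifold by Theorem \ref{main}. By Anderson's
gap theorem \cite{An}, a closed manifold with $\Ric=(n-1)g$ whose volume is
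sufficiently close to $\vol S^n$ is the unit sphere.
\end{proof}

\end{document}
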